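\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathfrak{R}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Bell correlation of the vacuum between arbitrarily distant local algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that, in any irreducible vacuum representation of a quantum field theory, every state of bounded energy violates a Bell inequality across any two spacelike separated regions. No postselection is involved. We then ask whether the inequality can be taken to be that of Clauser, Horne, Shimony and Holt. For the vacuum and two opposite wedges it can, in every model and at every distance. For two fixed bounded regions it cannot: once they are far enough apart, the vacuum of the free scalar field satisfies every Bell inequality with a given number of settings and outcomes. This answers a question left open by Halvorson and Clifton and solves the problem of long range vacuum correlations.
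\end{abstract}

\section{Introduction}

The vacuum of a quantum field is known to be nonclassical in several ways. Summers and Werner showed that it violates the CHSH form of Bell's inequality~\cite{bell,chsh} maximally across complementary wedges~\cite{sw}, although with a mass gap the largest possible violation decays exponentially as the regions separate~\cite{sw95}. For arbitrary spacelike separated regions, Halvorson and Clifton~\cite{hc} proved that an open dense set of states violates the CHSH inequality, and that states of bounded energy are at least entangled. Verch and Werner~\cite{vw} strengthened entanglement to distillability. Violations at any distance have also been obtained after conditioning on the success of local operations, by Landau~\cite{landau} and, for detectors coupled to a free field, by Reznik, Retzker and Silman~\cite{rrs}.

These results do not say whether the vacuum itself, with no runs discarded, violates a Bell inequality between distant regions. The dense set of~\cite{hc} is not known to contain any of the states of physical interest, and that paper ends by asking whether the vacuum retains some CHSH correlation across arbitrary spacelike separated regions. The question whether a violation is possible for regions arbitrarily far apart, in particular for the massive free scalar field, is Problem~12 of the list~\cite{oqp}. Our purpose is to settle both questions. We prove the following.
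\begin{enumerate}
\item For any two spacelike separated regions, \emph{every} state of bounded energy violates a Bell inequality with finitely many two-outcome measurements (Proposition~\ref{main}).
\item For opposite wedges at any distance, and hence for suitably large bounded regions at any distance, the vacuum violates the CHSH inequality (Proposition~\ref{wedge}).
\item For the free scalar field and regions of fixed size, the vacuum satisfies all CHSH inequalities beyond a finite distance. The same holds for Bell inequalities of any bounded size (Proposition~\ref{free}).
\end{enumerate}
The first two results hold in every model. The third shows that in the first the inequality must be allowed to depend on the regions.

In section~2 we give two criteria, one for the violation of Bell inequalities and one for their validity, that apply to any pair of commuting algebras. In section~3 we combine the first with a quantitative Reeh--Schlieder theorem. Section~4 treats wedges by modular theory. Finally, in section~5 we apply the second criterion to the free field.

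\section{Bell correlation and rare events}

Let $\R_1,\R_2$ be commuting von Neumann algebras and let $\varphi$ be a state of the algebra they generate. An \emph{effect} is an operator $0\le P\le I$, and a \emph{measurement} is a finite family of effects with sum $I$. Choose $k$ measurements with $k$ outcomes in each algebra. Label their effects by \emph{events} $i=(x,a)$ and $j=(y,b)$, where $x,y$ are settings and $a,b$ are outcomes. The table $r(i,j)=\varphi(P_iQ_j)$ is a \emph{behavior}: it is a probability distribution for each $(x,y)$, and its marginals $p(i),q(j)$ do not depend on the other party's setting. A behavior is \emph{local} if it is a convex combination of behaviors of product form, that is, if it has a local hidden variable model. We call $\varphi$ \emph{$k$-local} if all behaviors obtained in this way are local, and \emph{nonlocal} if it fails to be $k$-local for some $k$. The nonlocal states form a norm open set.

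As in~\cite{sw95,hc}, let $\beta(\varphi)$ be the supremum of $\frac12|\varphi(A_1(B_1+B_2)+A_2(B_1-B_2))|$ over self-adjoint contractions $A_i\in\R_1$, $B_j\in\R_2$. A $2$-local state has $\beta(\varphi)=1$. Substituting $A_i=2P_i-I$ and $B_j=2Q_j-I$, we see that $\beta(\varphi)>1$ whenever there are effects with
\begin{equation}\label{ch}
\varphi(P_1Q_1+P_1Q_2+P_2Q_1-P_2Q_2-P_1-Q_1)>0 .
\end{equation}

Our first criterion says that a maximally entangled state of high dimension need only be extractable with a very small probability $\kappa$. The underlying idea, that the detection efficiency needed for a Bell test falls exponentially with the dimension, is due to Massar~\cite{massar}; see~\cite{llnrs} for versions that tolerate noise. We give a direct proof from the level-one inequality of Boolean analysis~\cite{od}.

\begin{prop}\label{filter}
Let $N\ge1$, and let $X_0,\dots,X_N\in\R_1$ and $Y_0,\dots,Y_N\in\R_2$ be contractions. Suppose that $\kappa>2(N+1)^4e^{-\sqrt N/2}$ and that, for all $i,j,k,l$,
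\[
\bigl|\varphi\bigl((X_iY_j)^*X_kY_l\bigr)-\kappa\,\delta_{ij}\delta_{kl}\bigr|\le\frac{\kappa}{3(N+1)^4}.
\]
Then $\varphi$ violates a Bell inequality with $2^N$ two-outcome measurements on each side.
\end{prop}

\begin{proof}
Let $u,v$ be independent and uniform in $\{\pm1\}^N$, and put $t=\sqrt N/2$. We claim that
\begin{equation}\label{bi}
\Ex\bigl[(u\cdot v-t)f(u)g(v)\bigr]\le e^{-t}
\end{equation}
for all $f,g$ with values in $[0,1]$. We may assume that $\alpha=\Ex f$ and $\alpha'=\Ex g$ are nonzero. Put $m=\Ex[uf(u)]/\alpha$ and $m'=\Ex[vg(v)]/\alpha'$. By Jensen's inequality,
\[
e^{|m|^2}\le\alpha^{-1}\Ex[f(u)e^{m\cdot u}]\le\alpha^{-1}e^{|m|^2/2}.
\]
Thus $|m|^2\le2\log(1/\alpha)$, and likewise for $m'$. The left side of~\eqref{bi} is therefore $\alpha\alpha'(m\cdot m'-t)\le\alpha\alpha'\log(e^{-t}/\alpha\alpha')\le e^{-t}$. By convexity, \eqref{bi} remains true if $f(u)g(v)$ is replaced by the probability, in a local behavior, that both parties obtain their first outcome at settings $u,v$.

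Now let $X(u)=(N+1)^{-1}(X_0+N^{-1/4}\sum_{i\ge1}u_iX_i)$, and define $Y(v)$ in the same way. The effects $P_u=X(u)^*X(u)$ and $Q_v=Y(v)^*Y(v)$ satisfy
\[
\bigl|(N+1)^4\varphi(P_uQ_v)-\kappa(1+S/\sqrt N)^2\bigr|\le\kappa/3,\qquad S=u\cdot v .
\]
Since $\Ex S=\Ex S^3=0$ and $\Ex S^2=N$, we have $\Ex[(S-t)(1+S/\sqrt N)^2]=\sqrt N$ and $\Ex|S-t|\le\frac32\sqrt N$. Hence
\[
\Ex[(S-t)\varphi(P_uQ_v)]\ge\frac{\kappa\sqrt N}{2(N+1)^4}>e^{-t}.\qedhere
\]
\end{proof}

In the other direction, norm closeness to a product state does not by itself make a state local, as the density theorem of~\cite{hc} shows. What is needed is control of rare events from both sides.

\begin{prop}\label{local}
For each $k$ there is an $\epsilon>0$ such that a behavior with $k$ settings and $k$ outcomes is local whenever, for all $i,j$,
\begin{equation}\label{two}
e^{-\epsilon}\bigl(p(i)q(j)\bigr)^{1+\epsilon}\le r(i,j)\le e^{\epsilon}\bigl(p(i)q(j)\bigr)^{1-\epsilon}.
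\end{equation}
\end{prop}

\begin{proof}
Otherwise there is a sequence of nonlocal behaviors satisfying~\eqref{two} with $\epsilon\to0$. We may assume that they all have the same set of events of nonzero probability, and that this set is as small as possible among such sequences. Discard the other events. Passing to a subsequence, and exchanging the parties if necessary, we may assume that a fixed event $i_0=(x_0,a_0)$ has the smallest marginal probability $p_0$ on either side, and that $p_0$ converges.

If the limit is positive, then $r(i,j)/p(i)q(j)\to1$ for all $i,j$. For outcome assignments $(a_x),(b_y)$, write $i_x=(x,a_x)$ and $j_y=(y,b_y)$. The weights
\[
\prod_xp(i_x)\prod_yq(j_y)\Bigl[1+\sum_{x,y}\Bigl(\frac{r(i_x,j_y)}{p(i_x)q(j_y)}-1\Bigr)\Bigr]
\]
are eventually nonnegative and have the pair marginals $r$. So $r$ is eventually local, a contradiction.

Suppose then that $p_0\to0$. For each $x\ne x_0$ let $i_x$ be a most probable event at setting $x$, so that $p(i_x)\ge1/k$. Put $r_0(i,j)=r(i_0,j)$ if $i$ is $i_0$ or one of the $i_x$, and $r_0(i,j)=0$ otherwise. Then $r_0/p_0$ is a product behavior. Since $q(j)\ge p_0$, \eqref{two} gives
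\[
\frac{r(i_0,j)}{r(i_x,j)}\le e^{2\epsilon}k^{1+\epsilon}p_0^{1-3\epsilon}\to0 .
\]
Also $r(i_0,j)/q(j)\le e^{\epsilon}p_0^{1-2\epsilon}\to0$ and $p_0/p(i_x)\to0$. Thus $r'=(r-r_0)/(1-p_0)$ is eventually a behavior. In it $i_0$ has probability zero, while all joint and marginal probabilities not involving $i_0$ have changed by factors tending to $1$. So $r'$ satisfies~\eqref{two} with some $\epsilon'\to0$. It is nonlocal because $r$ is, and this contradicts minimality.
\end{proof}

\section{Bounded energy states and arbitrary regions}

From now on, $O\mapsto\R(O)$ is a net of von Neumann algebras over the nonempty open subsets of Minkowski spacetime of dimension $D\ge3$, in an irreducible vacuum representation on $\Hi$, with $\dim\Hi>1$. That is, we assume isotony, microcausality and weak additivity, covariance under translations $U(x)$ that satisfy the spectrum condition, and an invariant unit vector $\Omega$. The algebra of an unbounded region is generated by those of its bounded subregions. We write $\omega$ for the vacuum state, $A(x)=U(x)AU(x)^*$, $e_0,e_1,\dots$ for the coordinate vectors, and $|x|$ for the Euclidean norm. Let $\Pi_E$ be the spectral projection of the Hamiltonian for $[0,E]$. A normal state $\varphi$ has \emph{bounded energy} if $\varphi(\Pi_E)=1$ for some $E$.

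We use three standard facts~\cite{haag,hor}.
\begin{enumerate}
\item[(a)] $\Omega$ is cyclic for every $\R(O)$, and is separating if $O$ has a nonempty spacelike complement (Reeh--Schlieder).
\item[(b)] Every $\R(O)$ is nonabelian, indeed of infinite type.
\item[(c)] If a bounded sequence $B_n$ eventually commutes with each local operator, then $B_n-\omega(B_n)I\to0$ weakly. This follows from irreducibility.
\end{enumerate}

Call an operator $A$ \emph{regular} if $t\mapsto A(te_0)$ is smooth in norm and its derivatives at $0$ satisfy $\|\partial^kA\|\le C^{k+1}(k!)^s$ for some $C,s\ge1$. Call a compactly supported function on $\mathbb R$ regular if its derivatives obey bounds of the same form; such Gevrey cutoff functions exist with arbitrarily small support. The regular operators form a $*$-algebra, and smearing any operator in time with a regular function makes it regular.

Moreover, $f(A)$ is regular if $f$ and $A=A^*$ are. Indeed, the $j$th derivative of the map $A\mapsto e^{iuA}$ on self-adjoint operators has norm at most $|u|^j$. Fa\`a di Bruno's formula, which has at most $k!$ terms, then gives $\|\partial^ke^{iuA}\|\le(1+|u|)^kC^{2k}(k!)^{s+1}$, and we integrate this against $|\hat f(u)|$.

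\begin{lemma}\label{nil}
Every $\R(O)$ contains regular contractions $A_0,A_1,B_0,B_1$ and $F\ge0$ such that $F\neq0$ and $B_jA_i=\delta_{ij}F$.
\end{lemma}

\begin{proof}
Applying (b) to a smaller region and smearing, we find regular self-adjoint $A,B\in\R(O)$ that do not commute. If $f(A)Bg(A)$ vanished for all regular $f,g$ with disjoint supports, $B$ would commute with the spectral projections of $A$. So some multiple $Z$ of such an operator is a nonzero regular contraction, and $Z^2=0$. Take $A_0=B_0=Z^*Z$, $A_1=Z$, $B_1=Z^*ZZ^*$ and $F=(Z^*Z)^2$.
\end{proof}

The next lemma bounds the cost of imitating a long product of distant operators inside a small region. For free fields, quantitative forms of the Reeh--Schlieder theorem were obtained by a different method in~\cite{bkr}. Let $\mathcal N$ be the open ball of radius $\tau_0\le1$ about the origin.

\begin{lemma}\label{rs}
Let $O$ contain a translate of $O_0+\mathcal N$, let $\mathcal F\subset\R(O_0)$ be a finite set of regular contractions, and let $E\ge0$. There is a $K$ with the following property. If $L\ge2$ is an integer and $T=R_1(x_1)\cdots R_n(x_n)$, with $n\le L$, $R_k\in\mathcal F$ and $|x_k|\le L$, then some $X\in\R(O)$ satisfies
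\[
\|X\|\le\exp(L^K),\qquad\|(X-T)\Pi_E\|\le e^{-L}.
\]
\end{lemma}

\begin{proof}
After translating $O_0$ and $\mathcal F$ and increasing $L$ by a constant, we may assume $O_0+\mathcal N\subseteq O$. Let $\psi$ be a normal functional of norm at most $1$ on $\mathbf B(\Hi)$, and put $\epsilon=\sup\{|\psi(X\Pi_E)|:X\in\R(O),\ \|X\|\le1\}$. It suffices to prove
\begin{equation}\label{dual}
|\psi(T\Pi_E)|\le e^{-L}+\exp(L^K)\,\epsilon .
\end{equation}
For then the Hahn--Banach theorem places $T\Pi_E$ in the ultraweakly compact convex set of operators $X\Pi_E+Y$ with $X\in\R(O)$, $\|X\|\le\exp(L^K)$ and $\|Y\|\le e^{-L}$.

Put $u_k=2Lke_0+x_k/2$, $v_k=2Lke_0-x_k/2$ and $y_k=zu_k+wv_k$. With $b=4EL^2$, define
\[
\Phi(z,w)=e^{ib(z+w)}\,\psi\bigl(U(y_1)R_1U(y_2-y_1)R_2\cdots R_nU(-y_n)\Pi_E\bigr).
\]
The vectors $u_1,v_1,u_k-u_{k-1},v_k-v_{k-1}$ lie in the forward cone, and $\|U(-y_n)\Pi_E\|\le e^{b\im(z+w)}$ for $\im z,\im w\ge0$. By the spectrum condition, $\Phi$ is therefore continuous and bounded by $1$ for $\im z,\im w\ge0$, and holomorphic in each variable in the open upper half-plane. Also $\Phi(1,-1)=\psi(T\Pi_E)$.

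Let $\tau=\tau_0/6L^2$. For $z,w\in[-\tau,\tau]$ all $y_k$ lie in $\mathcal N$, so $|\Phi|\le\epsilon$ there. For $0<t\le1$, the harmonic measure of $[-\tau,\tau]$ at $\pm1+it$ is at least $\tau t/8$. Applying the two-constants theorem in each variable, we find that $h(t)=\Phi(1+t,-1+t)$ satisfies
\begin{equation}\label{small}
|h(it)|\le\epsilon^{(\tau t/8)^2},\qquad0<t\le1 .
\end{equation}

For real $t$ we have $h(t)=e^{2ibt}\psi\bigl(\prod_kR_k(x_k+4Lkte_0)\,\Pi_E\bigr)$. Leibniz's rule gives $|h^{(r)}(t)|\le(CL^3r^s)^r$, where $C,s\ge1$ depend only on $\mathcal F$ and $E$. Since $h$ is the Poisson integral of its boundary values, this bound holds in the whole upper half-plane. Take $r=L+1$ and $\sigma=(eCL^3r^s)^{-1}$. The $r$th finite difference with step $i\sigma$ satisfies
\[
\Bigl|\sum_{j=0}^r(-1)^j\binom rjh(ij\sigma)\Bigr|\le\sigma^r\sup|h^{(r)}|\le e^{-r}.
\]
With~\eqref{small} this gives $|h(0)|\le e^{-r}+2^r\epsilon^\theta$, where $\theta=(\tau\sigma/8)^2$. If $\epsilon\le(2e)^{-r/\theta}$, then $|h(0)|\le2e^{-r}\le e^{-L}$. Otherwise $|h(0)|\le1\le(2e)^{r/\theta}\epsilon$. As $r/\theta$ is bounded by a polynomial in $L$, \eqref{dual} follows.
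\end{proof}

\begin{prop}\label{main}
Let $O_1,O_2$ be any two spacelike separated open regions. Every state $\varphi$ of bounded energy is nonlocal for $\R(O_1),\R(O_2)$. It violates a Bell inequality with finitely many two-outcome measurements.
\end{prop}

Note that the states of bounded energy are norm dense in the normal states. So the nonlocal states form an open dense set that contains the vacuum and all the other states which were shown in~\cite{hc} to be entangled on account of their bounded energy.

\begin{proof}[Proof of the proposition:]
We may assume $O_1$ bounded. Choose a bounded $O_0$ and a ball $\mathcal N$ so that both $O_1$ and $O_2$ contain translates of $O_0+\mathcal N$, and take $A_i,B_j,F\in\R(O_0)$ from Lemma~\ref{nil}. By (a), $\mu=\omega(F^2)/2$ is positive. Put $\xi_k=(k_0+k)\lambda e_1$ for $k\ge1$. For large $\lambda$ and $k_0$, the regions $O_0+\xi_k$ are spacelike to one another and to $O_1$. By (c) we may also assume that the commuting effects $F_k=F(\xi_k)^2$ satisfy $\varphi(F_k)\ge\mu$.

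Given $n$, let $M=\lceil2n/\mu\rceil$. For $t_1,\dots,t_M\in[0,1]$, the sum of $t_{k_1}\cdots t_{k_n}$ over $n$-tuples of distinct indices is at least $(\sum_kt_k-n)_+^n$. By Jensen's inequality, the corresponding sum of the numbers $\varphi(F_{k_1}\cdots F_{k_n})$ is at least $(M\mu/2)^n$. It has at most $M^n$ terms. Hence there are distinct $x_1,\dots,x_n$ among $\xi_1,\dots,\xi_M$ for which
\[
\mathbf F=F(x_1)\cdots F(x_n)\quad\text{satisfies}\quad\varphi(\mathbf F^2)\ge(\mu/2)^n .
\]
For $i,j\in\{0,1\}^n$ put $\mathbf A_i=\prod_kA_{i_k}(x_k)$ and $\mathbf B_j=\prod_kB_{j_k}(x_k)$. By microcausality, $\mathbf B_j\mathbf A_i=\delta_{ij}\mathbf F$, and $\mathbf B_j$ commutes with $\R(O_1)$.

Fix $E$ with $\varphi(\Pi_E)=1$, and let $K$ serve in Lemma~\ref{rs} for both regions. For large $n$ we have $|x_k|\le n^2$. With $L=n^2$, the lemma gives $X_i\in\R(O_1)$ such that
\[
\|X_i\|\le\exp(n^{2K}),\qquad\|(X_i-\mathbf A_i)\Pi_E\|\le e^{-n^2}.
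\]
With $L'=n^{2K}+n^2$, where we take $K$ to be an integer, it gives $Y_j\in\R(O_2)$ such that
\[
\|Y_j\|\le\Gamma:=\exp(L'^K),\qquad\|(Y_j-\mathbf B_j)\Pi_E\|\le e^{-L'}.
\]
Since $X_i$ commutes with $\mathbf B_j$,
\[
(X_iY_j-\delta_{ij}\mathbf F)\Pi_E=X_i(Y_j-\mathbf B_j)\Pi_E+\mathbf B_j(X_i-\mathbf A_i)\Pi_E,
\]
and this has norm at most $2e^{-n^2}$. Consequently
\[
\bigl|\varphi\bigl((X_iY_j)^*X_kY_l\bigr)-\varphi(\mathbf F^2)\delta_{ij}\delta_{kl}\bigr|\le8e^{-n^2}.
\]
Apply Proposition~\ref{filter} to the contractions $X_i/\Gamma$ and $Y_j/\Gamma$, with $N=2^n-1$ and $\kappa=\Gamma^{-4}\varphi(\mathbf F^2)$. For large $n$ its error condition holds because $8e^{-n^2}\le(\mu/32)^n/3$. Its condition on $\kappa$ holds because $\log(1/\kappa)$ is bounded by a polynomial in $n$, while $\sqrt N$ grows exponentially.
\end{proof}

\section{The vacuum across distant wedges}

Proposition~\ref{main} uses a great many settings. We now show that two suffice if the regions are allowed to be large. For $d>0$, let
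\[
W_1=\{x^1>|x^0|+d\},\qquad W_2=\{x^1<-|x^0|\}.
\]
In a dilation invariant theory the distance $d$ can be scaled away, so the case of interest is that of a theory with a length scale. The use of modular spectral theory to construct Bell observables goes back to~\cite{sw}. Our choice of observables is modelled on the arguments of Hardy and Eberhard~\cite{hardy}.

Let $S_k=J_k\Delta_k^{1/2}$ be the Tomita operator of $(\R(W_k),\Omega)$. Write $U(sn)=e^{isT}$, where $n=e_0\pm e_1$, so that $T\ge0$. Since $U(se_1)\ne I$ for some $s$ by (c), we can choose the sign so that $T\ne0$. For $s\geq0$, translation by $sn$ maps one wedge into itself, and translation by $-sn$ maps the other into itself. Relabelling if necessary, let the first be $W_1$. Borchers' theorem~\cite{borchers} on such half-sided translations with positive generator states that
\[
\Delta_1^{it}T\Delta_1^{-it}=e^{-2\pi t}T,\qquad\Delta_2^{it}T\Delta_2^{-it}=e^{2\pi t}T,\qquad J_kTJ_k=T .
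\]
Thus $\Hi_0=(\ker T)^\perp$ is a nonzero subspace, orthogonal to $\Omega$, that reduces $\Delta_k$ and $J_k$. The spaces $\mathcal D_k=\dom S_k\cap\Hi_0$ are dense in $\Hi_0$. The unitaries $M_\nu=T^{i\nu}$ on $\Hi_0$ preserve them and satisfy, for real $\nu$,
\begin{equation}\label{shift}
S_1M_\nu=e^{-\pi\nu}M_{-\nu}S_1,\qquad S_2M_{-\nu}=e^{-\pi\nu}M_\nu S_2 .
\end{equation}
Since $M_\nu$ shifts the spectrum of $\log\Delta_1$ by $-2\pi\nu$, it tends weakly to $0$ as $|\nu|\to\infty$. For $\phi\in\mathcal D_1$ and $\psi\in\mathcal D_2$, microcausality gives
\[
c(\phi,\psi):=\ip{\phi}{S_2\psi}=\ip{\psi}{S_1\phi}.
\]
(Inner products are antilinear in the first argument.)

\begin{lemma}\label{hardy}
There are unit vectors $\phi_1,\phi_2\in\mathcal D_1$ and $\psi_1,\psi_2\in\mathcal D_2$ such that $c_{ij}=c(\phi_i,\psi_j)$ satisfy
\[
|c_{11}|^2+|c_{12}|^2+|c_{21}|^2-|c_{22}|^2>\|S_1\phi_1\|^2+\|S_2\psi_1\|^2 .
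\]
\end{lemma}

\begin{proof}
By density we can choose $\phi_1,\psi_1$ with $c_{11}\ne0$. We claim that the pairs $(\phi,\psi)$ with $c(\phi,\psi)=0$ are dense in $\Hi_0\times\Hi_0$. Let $\phi\in\mathcal D_1$, $\psi\in\mathcal D_2$ and $\epsilon>0$, and put $\phi'=\phi+\epsilon M_{-\nu}\phi_1$. As $\nu\to\infty$, $c(\phi',\psi)$ stays bounded, while by~\eqref{shift}
\[
|c(\phi',M_\nu\psi_1)|\ge\epsilon e^{\pi\nu}|c_{11}|-\|S_1\phi\|\to\infty .
\]
Hence $c(\phi',\psi+tM_\nu\psi_1)=0$ for some $t$ that tends to $0$, proving the claim.

We may therefore choose $\phi_2,\psi_2$ with $c_{22}=0$ as close as we like to the unit vectors in the directions of $S_2\psi_1$ and $S_1\phi_1$, respectively. Then $|c_{21}|$ and $|c_{12}|$ are as close as we like to $\|S_2\psi_1\|$ and $\|S_1\phi_1\|$.
\end{proof}

\begin{prop}\label{wedge}
For every $d>0$ there are bounded regions $O_1\subset W_1$ and $O_2\subset W_2$ such that $\beta(\omega)>1$ for $\R(O_1),\R(O_2)$.
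\end{prop}

\begin{proof}
Fix the vectors of Lemma~\ref{hardy}, and let $q=e^{-2\pi\nu}$ with $\nu$ large. By Kaplansky's density theorem, the vectors obtained from $\Omega$ by operators localized in bounded subsets of $W_k$ form a core for $S_k$. By~\eqref{shift}, there are thus local $X_i\in\R(W_1)$ and $Y_j\in\R(W_2)$ such that, up to errors of norm $O(q)$,
\begin{equation}\label{modes}
\begin{aligned}
X_i^*\Omega&=M_\nu\phi_i,&X_i\Omega&=\sqrt q\,M_{-\nu}S_1\phi_i,\\
Y_j^*\Omega&=M_{-\nu}\psi_j,&Y_j\Omega&=\sqrt q\,M_\nu S_2\psi_j .
\end{aligned}
\end{equation}
Subtracting constants of size $O(q)$ and multiplying by factors $1+O(q)$, we arrange that $\omega(X_i)=\omega(Y_j)=0$ and $\omega([X_i,X_i^*])=\omega([Y_j,Y_j^*])=1$.

Translation along $e_2$ preserves both wedges. Put
\[
\bar X_i=n^{-1/2}\sum_{k=1}^nX_i(k\lambda e_2),\qquad P_i=\min(\bar X_i^*\bar X_i,1),
\]
and define $\bar Y_j,Q_j$ likewise. As $\lambda\to\infty$, the $n$ translates commute, and by (c) they become independent in the vacuum. The quantum central limit theorem~\cite{gvw} says that the moments of normalized sums of independent centered copies converge to those given by Wick's rule with the same two-point function. So let $n\to\infty$, with $\lambda$ growing sufficiently fast. For each pair $i,j$, the moments of $\bar X_i,\bar Y_j$ and their adjoints converge to those of two commuting oscillator modes $a,b$ in a quasifree state. By~\eqref{modes} and the weak convergence $M_{2\nu}\to0$,
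\begin{gather*}
\langle a^*a\rangle=q\|S_1\phi_i\|^2+o(q),\qquad\langle b^*b\rangle=q\|S_2\psi_j\|^2+o(q),\\
\langle ab\rangle=\sqrt q\,c_{ij}+O(q),\qquad\langle a^*b\rangle=O(q),\qquad\langle a^2\rangle,\langle b^2\rangle=o(\sqrt q).
\end{gather*}
The number operators $N=a^*a$ and $N'=b^*b$ have finite exponential moments, so their joint distribution is determined by its moments. The joint distribution of $\bar X_i^*\bar X_i$ and $\bar Y_j^*\bar Y_j$ therefore converges weakly to it. In particular, $\omega(P_iQ_j)$ tends to the probability that $N\ge1$ and $N'\ge1$.

For nonnegative integers $N,N'$, the indicator of this event lies between $NN'-N(N-1)-N'(N'-1)$ and $NN'$. Wick's rule gives
\begin{align*}
\langle NN'\rangle&=\langle N\rangle\langle N'\rangle+|\langle ab\rangle|^2+|\langle a^*b\rangle|^2=q|c_{ij}|^2+o(q),\\
\langle N(N-1)\rangle&=2\langle N\rangle^2+|\langle a^2\rangle|^2=o(q),
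\end{align*}
and similarly for $N'$. Hence $\lim_n\omega(P_iQ_j)=q|c_{ij}|^2+o(q)$, while $\lim_n\omega(P_i)\le\langle N\rangle$ and $\lim_n\omega(Q_j)\le\langle N'\rangle$. By Lemma~\ref{hardy}, inequality~\eqref{ch} holds if $\nu$, and then $n$, are large enough. The four effects are localized in bounded regions.
\end{proof}

\section{The free field in distant bounded regions}

The regions in Proposition~\ref{wedge} depend on $d$. We show finally that this cannot be avoided. Clustering already implies that any \emph{fixed} observables stop violating a Bell inequality by a given amount when they are moved apart. The difficulty is to exclude all violations, however small, for all observables at once. We do so by proving~\eqref{two}, which is an analogue of the hypercontractive inequalities of Nelson and Borell~\cite{nelson}.

Consider the free scalar field of mass $m\ge0$, with one-particle space $\mathfrak h$. Write $[f]\in\mathfrak h$ for the vector that the smeared field creates from $\Omega$. For $h\in\mathfrak h$, let $W(h)=\exp i(a^*(h)+a(h))$, and let $e(h)=e^{a^*(h)}\Omega$. Thus $\ip{e(h')}{e(h)}=e^{\ip{h'}{h}}$ and $W(h)\Omega=e^{-\|h\|^2/2}e(ih)$. The algebra $\R(O)$ is generated by the $W([f])$ with $f$ a real test function supported in $O$. Fix $r>0$ and put
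\[
O_1=\{|x^0|+|\mathbf x|<r\},\qquad O_2=O_1+a,\qquad a=(0,\mathbf a),\quad|\mathbf a|>2r .
\]

Let $\mathcal K\subset\mathfrak h$ be the real subspace of all $k$ with $\im\ip{k}{[f]}=0$ for every real $f$ supported in $O_1\cup O_2$. For $k\in\mathcal K$, $W(k)$ commutes with $\R_{12}=\R(O_1)\vee\R(O_2)$. By the one-particle Reeh--Schlieder theorem, $\mathcal K+i\mathcal K$ is dense and $\mathcal K\cap i\mathcal K=0$. So $S:k_1+ik_2\mapsto k_1-ik_2$ is closed and densely defined. The operator $\Lambda=(1+S^*S)^{1/2}\ge1$ has domain $\mathcal K+i\mathcal K$, and
\begin{equation}\label{graph}
\|\Lambda(k_1+ik_2)\|^2=2\|k_1\|^2+2\|k_2\|^2 .
\end{equation}
Fix $0<\gamma<1$. The following estimate is in the spirit of Wang's Harnack inequality~\cite{wang}.

\begin{lemma}\label{harnack}
There is a $C$, depending only on $\gamma$, such that for every effect $X\in\R_{12}$ and every $h\in\dom\Lambda^\gamma$,
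\[
\|X^{1/2}e(h)\|\le\omega(X)^{\gamma^2/2}\exp\bigl(C\|\Lambda^\gamma h\|^2\bigr).
\]
\end{lemma}

\begin{proof}
First let $h=i(k_1+ik_2)$ with $k_1,k_2\in\mathcal K$. With $\sigma=1-\gamma$, put
\[
k(\zeta)=\frac{\cos\zeta}{\cosh\sigma}\,k_1+\frac{\sin\zeta}{\sinh\sigma}\,k_2,\qquad0\le\im\zeta\le1 .
\]
Then $ik(i\sigma)=h$, and $\|k(\zeta)\|$ is bounded by a constant times $\|\Lambda h\|$. The holomorphic function $X^{1/2}e(ik(\zeta))$ has norm at most $e^{\|k(\zeta)\|^2/2}$. For real $\zeta$, $W(k(\zeta))$ commutes with $X$, so the norm is exactly $\omega(X)^{1/2}e^{\|k(\zeta)\|^2/2}$. The three lines theorem gives
\[
\|X^{1/2}e(h)\|\le\omega(X)^{\gamma/2}\exp(C\|\Lambda h\|^2).
\]
For general $h$, apply the three lines theorem again, to $X^{1/2}e(\Lambda^{\gamma-z}h)$ on $0\le\re z\le1$ at the point $z=\gamma$. Use the trivial bound on $\re z=0$ and the bound just proved on $\re z=1$.
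\end{proof}

Let $\mathcal L$ be the real Hilbert space of pairs $\ell=(h,h')$ of vectors in $\dom\Lambda^\gamma$, with $\|\ell\|^2=\|\Lambda^\gamma h\|^2+\|\Lambda^\gamma h'\|^2$. For $k\in\mathfrak h$ write $\ell(k)=\ip kh+\ip{h'}k$. For complex $c$ put $c\ell=(ch,\bar ch')$, so that $(c\ell)(k)=c\,\ell(k)$. We next show that the correlation between the two regions is small in a sense adapted to $\mathcal L$.

\begin{lemma}\label{decomp}
Let $\eta>0$. If $|\mathbf a|$ is large enough, there is a finite positive measure $\nu$ on $\mathcal L$ such that $\int\|\ell\|^2d\nu\le\eta$ and
\[
\ip{[f_1]}{[f_2]}=\int\ell([f_1+f_2])^2\,d\nu(\ell)
\]
for all real test functions $f_1,f_2$ supported in $O_1,O_2$ respectively.
\end{lemma}

\begin{proof}
Choose $T>0$ so large that the horizontal sides of the rectangle $|\re\theta|\le T$, $0\le\im\theta\le\pi$ have harmonic measure at least $\gamma'=(1+\gamma)/2$ at every point of $i[0,\pi]$. Put $\rho=5re^T$, and assume $|\mathbf a|>4\rho e^T$. Let $\Sigma=\{s\in\mathbb R^D:\rho\le|s|\le2\rho\}$.

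\emph{A Green's formula.} The two-point function extends to a holomorphic function $G(z)$ of complex vectors $z$ with $|\mathbf z|^2_{\mathbb C}-(z^0)^2\notin(-\infty,0]$, where $|\mathbf z|_{\mathbb C}^2=\sum_{k\ge1}(z^k)^2$. For $s\in\mathbb R^D$ put $\hat s=(is^0,\mathbf s)$. Then $G(\hat s)$ is the fundamental solution of $\mathcal D=-\Delta+m^2$ on $\mathbb R^D$, and it tends to $0$ at infinity with all its derivatives. Take a smooth $\chi$ equal to $1$ for $|s|\le\rho$ and to $0$ for $|s|\ge2\rho$, and set
\[
\kappa(s,t)=\mathcal D_s\mathcal D_t\bigl[\chi(s)\chi(t-a)G(\hat s-\hat t)\bigr].
\]
This function is smooth and supported in $\Sigma\times(\Sigma+a)$. Each of its derivatives tends to $0$ in $L^1$ as $|\mathbf a|\to\infty$. For $x,y\in\mathbb R^D$,
\[
\iint G(\hat x-\hat s)\,\kappa(s,t)\,G(\hat y-\hat t)\,ds\,dt=\chi(x)\chi(y-a)G(\hat x-\hat y).
\]
Let $\mathbf x$ and $\mathbf y$ each lie within $r$ of $0$ or of $\mathbf a$. Since $\rho>4r$, we can continue this identity analytically in both time variables over the complex disc of radius $r$. For real $x,y\in O_1\cup O_2$, the right side becomes $1_{O_1}(x)1_{O_2}(y)G(x-y)$. Hence, with $f=f_1+f_2$,
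\begin{equation}\label{green}
\ip{[f_1]}{[f_2]}=\iint\kappa(s,t)V(s)V(t)\,ds\,dt,\qquad V(s)=\int f(x)G(x-\hat s)\,dx .
\end{equation}

\emph{Smearing.} Let $L$ be the $D$th power of the spatial Laplacian. Cutting off its fundamental solution, we can write $\delta=g_0+Lg_1$ on $\mathbb R^{D-1}$, with $g_0,g_1$ real, radial, continuous and supported in $|\mathbf y|<r$. Near $\Sigma\cup(\Sigma+a)$ we then have $V=V_0+LV_1$, where $V_j$ is the spatial convolution of $V$ with $g_j$. Let $[g_j]\in\mathfrak h$ be the vector created by the time-zero field smeared with $g_j$, and put $k_{j,s}=U(i|s^0|,\mathbf s)[g_j]$. Then $V_j(s)=\ip{[f]}{k_{j,s}}$ for $s^0>0$, and $V_j(s)=\ip{k_{j,s}}{[f]}$ for $s^0<0$.

\emph{A uniform bound.} We claim that $\|\Lambda^\gamma k_{j,s}\|$ is bounded for $s\in\Sigma\cup(\Sigma+a)$, uniformly in $\mathbf a$. By symmetry it suffices to consider $s=|s|(\sin\alpha,\cos\alpha\,\mathbf n)\in\Sigma$, with $0\le\alpha\le\pi/2$ and $|\mathbf n|=1$. On the rectangle, put
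\[
z(\theta)=|s|(\sinh\theta,\cosh\theta\,\mathbf n),\qquad k(\theta)=U(z(\theta))[g_j].
\]
Since $\im z(\theta)$ lies in the closed forward cone, $k(\theta)$ is continuous, holomorphic in the interior, and bounded in norm by $\|[g_j]\|$. Also $k(i\alpha)=k_{j,s}$. On the horizontal sides $z=z(\theta)$ is real, with
\[
|\mathbf z|-|z^0|\ge\rho e^{-T}=5r,\qquad|\mathbf z|+|z^0|\le2\rho e^T .
\]
There the support of $g_j$, translated by $z$, is spacelike to $O_1\cup O_2$, so $k(\theta)\in\mathcal K$.

Let $E_n$ be the spectral projection of $\Lambda$ for $[e^n,e^{n+1})$. By~\eqref{graph}, $\|E_nk(\theta)\|\le\sqrt2e^{-n}\|[g_j]\|$ on the horizontal sides. The two-constants theorem gives $\|E_nk_{j,s}\|\le\sqrt2e^{-n\gamma'}\|[g_j]\|$. Since $\gamma'>\gamma$, summing over $n\ge0$ proves the claim.

Thus $V_j(s)=\ell_{j,s}([f])$ for a measurable family $\ell_{j,s}\in\mathcal L$ that is bounded uniformly in $\mathbf a$. Integrating by parts in~\eqref{green},
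\[
\ip{[f_1]}{[f_2]}=\sum_{j,j'=0}^1\iint(L_s^jL_t^{j'}\kappa)(s,t)\,\ell_{j,s}([f])\,\ell_{j',t}([f])\,ds\,dt .
\]
Now use $4\ell\ell'=(\ell+\ell')^2+(i\ell-i\ell')^2$, and absorb the sign of the kernel into the functionals. This gives a positive measure $\nu$ with uniformly bounded support, whose total mass tends to $0$ as $|\mathbf a|\to\infty$.
\end{proof}

\begin{prop}\label{free}
For the free scalar field, and for every $r$ and $k$, there is a distance $R$ such that the vacuum is $k$-local for $\R(O_1),\R(O_2)$ whenever $|\mathbf a|\ge R$. In particular, $\beta(\omega)=1$ beyond a finite distance.
\end{prop}

\begin{proof}
For $\ell=(h,h')\in\mathcal L$ and $X\in\R_{12}$, put $F_X(\ell)=e^{-\ip{h'}h}\ip{e(h')}{Xe(h)}$. Normal ordering gives
\[
F_{W([f])}(\ell)=\omega(W([f]))\,e^{i\ell([f])}.
\]
In general $|F_X(\ell)|\le\|X\|e^{\|\ell\|^2}$. If $X$ is an effect, Lemma~\ref{harnack} gives
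\begin{equation}\label{Fbound}
|F_X(\ell)|\le\omega(X)^{\gamma^2}e^{C'\|\ell\|^2},
\end{equation}
with $C'\ge1$ depending only on $\gamma$.

Take $\nu$ from Lemma~\ref{decomp}, with $8C'\eta<1$. Let $\ell$ be the centered Gaussian random vector in $\mathcal L$ with covariance $2\int\ell\otimes\ell\,d\nu$. This covariance has trace at most $2\eta$, so
\[
\Ex\,e^{2C'\|\ell\|^2}\le B:=(1-8C'\eta)^{-1/2}.
\]
For $f=f_1+f_2$ as in that lemma, put $w=\ip{[f_1]}{[f_2]}$, which is real. We have $\Ex\,e^{i\ell([f])}=e^{-w}$ and $\Ex\,e^{-\ell([f])}=e^{w}$. On the other hand, $W([f])=W([f_1])W([f_2])$, and its vacuum expectation is $e^{-w}\omega(W([f_1]))\,\omega(W([f_2]))$. It follows that
\[
\omega(PQ)=\Ex\bigl[F_P(\ell)F_Q(\ell)\bigr],\qquad\omega(P)\omega(Q)=\Ex\,F_{PQ}(i\ell)
\]
whenever $P\in\R(O_1)$ and $Q\in\R(O_2)$ are such Weyl operators. By linearity, Kaplansky's density theorem and dominated convergence, both identities hold for all $P\in\R(O_1)$ and $Q\in\R(O_2)$. For effects $P,Q$, \eqref{Fbound} now yields
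\[
\omega(PQ)\le B\bigl(\omega(P)\omega(Q)\bigr)^{\gamma^2},\qquad\omega(P)\omega(Q)\le B\,\omega(PQ)^{\gamma^2}.
\]
Let $\epsilon$ be given by Proposition~\ref{local}. Choose $\gamma$ with $\gamma^{-2}\le1+\epsilon$, then $\eta$ with $B\le e^{\epsilon\gamma^2}$, and then $R$ by Lemma~\ref{decomp}. Every vacuum behavior then satisfies~\eqref{two}, and so is local.
\end{proof}

By isotony, Proposition~\ref{free} applies to any two bounded regions as one of them is translated to spatial infinity. The question at the end of~\cite{hc} thus has a negative answer: the open dense set of CHSH violating states constructed there need not contain the vacuum. Problem~12 of~\cite{oqp} has a positive answer if the regions may grow with their separation, and a negative answer for the CHSH inequality if their size is fixed. Even in the latter case, Proposition~\ref{main} shows that the vacuum never acquires a local hidden variable model. The size of the smallest Bell inequality it violates is finite at every distance and tends to infinity with the distance. We have proved this divergence only for the free scalar field, and we do not know whether it holds in interacting theories.

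\end{document}
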